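# Coded caching achieves constant delay with polynomial subpacketization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that on the $K$-user shared link, for every fixed normalized cache size $\gamma>0$, all demands can be served with a delay independent of $K$ while each file is split into only $K^{O(1)}$ subpackets. This answers a question of Shangguan, Zhang and Ge. The best previous subpacketization at constant delay was $K^{O(\log\log K)}$. The result rests on bipartite graphs with $F$ vertices per side that decompose into $F^{\Omega(1)}$ induced matchings of size $\Omega(F)$. The previous record, from 2002, was $F^{\Omega(1/\log\log F)}$ such matchings. The construction resembles the user grouping of Lampiris and Elia, in which one mechanism separates groups and another separates the members of a group. Here the groups are random and overlapping, and no extra antennas are needed.

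## I. Introduction

In coded caching [1], a server holds $N$ files and serves $K$ users, each of which has cached a fraction $\gamma$ of the library. The scheme of Maddah-Ali and Niesen delivers any $K$ requests with delay below $1/\gamma$, however large $K$ is. To do so it splits each file into $\binom{K}{K\gamma}$ subpackets.

### A. The subpacketization bottleneck

The designs in [2], [3] reduce the base of this exponential. Shangguan, Zhang and Ge [4] proved that placement delivery arrays cannot combine constant delay and constant $\gamma<1$ with subpacketization linear in $K$. They left open whether *polynomial* subpacketization is possible.

Shanmugam, Tulino and Dimakis [5] reached linear subpacketization with delay $K^{\delta}$, using the graphs of [6]. Linear subpacketization is still actively studied (e.g., [7]), but by [4] such arrays have unbounded delay.

### B. Coded caching and induced matchings

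As [4], [5] show, the question is one about Ruzsa–Szemerédi graphs [8]. Subpackets are left vertices, transmissions are right vertices, and each user owns an induced matching. Constant delay calls for matchings of linear size.

Fischer et al. [9] constructed $F^{\Omega(1/\log\log F)}$ such matchings on $F$ vertices, and Goel, Kapralov and Khanna [10] made them nearly half-perfect. In caching terms this gives subpacketization $K^{O(\log\log K)}$. To our knowledge the exponent has not been improved, and it is still the one used in current streaming lower bounds [11].

### C. Preview of results and paper outline

We remove the $\log\log$ factor. Theorem 1 gives polynomially many induced matchings of linear size, and Theorem 2 gives constant delay with polynomial subpacketization for every $\gamma$.

The construction resembles an idea of Lampiris and Elia [12]. Caches need only remove the interference between *groups* of users, provided that something else separates the users within a group. In [12] that is zero-forcing. Here a group consists of the users whose labels agree on a randomly chosen set of symbols. Cheap auxiliary counters remove the out-of-group interference. A main layer of counters, which is effective only within a group, takes the place of the antennas. We apply this step at every node of a binary tree, and let the nodes share their counters.

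Borrowed ingredients include the counters and linear potentials of [9], the convexity argument of Behrend [13], random parity checks [14], and the second-moment method for mixtures [15]. The sharing of counters is in the spirit of catalytic memory [16].

Section II gives the model, Section III the construction and Section IV the results. Section V concludes, and the Appendix proves the four lemmas of Section III.

### D. Notation

We write $[n]=\{1,\dots,n\}$, and $\log$ is to base 2. Constants in $O(\cdot)$ and $\asymp$ are absolute. Total variation distance is $\mathrm{TV}$. We use $\mathrm{TV}\le\frac12\sqrt{\chi^2}$, and the fact that $1+\chi^2$ is multiplicative over independent components. A *good code* is a binary code of rate $1/10$ and relative distance at least $1/4$. Such codes exist by the Gilbert–Varshamov bound.

## II. System model

The library consists of $N$ files, each split into $S$ equal subpackets. Before the demands are known, each user stores at most a fraction $\gamma$ of each file. User $k$ then requests file $R_k$, and the server broadcasts over an error-free link. The delay $T$ is the worst-case length of the broadcast, measured in files.

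A family $M_1,\dots,M_K$ of matchings between sets $X$ and $Y$ is *induced* if, for $j\ne k$, no edge of $M_j$ has both endpoints covered by $M_k$. In particular the matchings are edge-disjoint.

## III. Description of the scheme

Users carry labels in $\{0,1\}^m$. We describe a *run* which, given a label $j$, turns a random subpacket state $x$ into a transmission state $y$. We then describe tests that each label $k$ applies to $x$ alone and to $y$ alone. The aim is that $j$ passes its own tests with constant probability, while no $k\ne j$ passes both.

Fix $\epsilon_0$ small enough, then an integer $b_0$ large enough, and let $m$ be large. Put
$$\epsilon_t=8^{-t}\epsilon_0,\qquad b_t=10^{4t}b_0,\qquad z_t=2^{b_t}.$$
Thus $z_t$ exceeds every fixed power of $b_t/\epsilon_t$ that occurs below. Let $\tau$ be the largest integer with $z_\tau\le m^{10^{-5}}$. Then $2^\tau$ and $1/\epsilon_\tau$ are at most $\log m$, and $m\le z_\tau^{10^9}$.

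### A. Layers of counters

A *layer* has $d$ symbols, and each label assigns to each symbol a value in $[q]$. A symbol owns two counters in $\{0,\dots,P-1\}$. If its value under $k$ is $a$, these counters have *weights* $c_i(k)$ equal to $a$ and $a^2$, and *steps* $u_i(k)$ equal to $2a$ and $-1$. Hence, summing over the two counters of a symbol with values $a_j$ and $a_k$,
$$\sum_i u_i(j)\,\big(c_i(j)-c_i(k)\big)=(a_j-a_k)^2. \tag{1}$$

A layer also has a rate $\rho$, which is the probability that a given symbol is pushed, and parameters $\eta,\mu,\epsilon$. Put $\sigma=\rho\sqrt d$. Let $P$ be the largest power of two not exceeding $\eta\sigma/(32q^2\mu)$, and let
$$\ell=\Big\lfloor \frac{\epsilon\eta P}{128q^5}\Big\rfloor,\qquad \kappa=\frac{2}{\ell P},\qquad E=\frac{q^9\mu^2}{\epsilon\eta^3}.$$
We call $E$ the *energy*. If $\sigma\ge E/\epsilon$, then $\ell\ge2$ and
$$\frac P\ell\asymp\frac{q^5}{\epsilon\eta},\qquad \frac{\rho}{\ell}\asymp\frac{q^7\mu}{\epsilon\eta^2\sqrt d},\qquad d\rho^2\kappa=O(E). \tag{2}$$

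*Pushing.* To push a counter with value $v$ and step $u=u_i(j)>0$, add $u$ to it with probability
$$f(v)=\frac1{u\ell}\min\Big\{\Big\lfloor \frac vu\Big\rfloor+1,\ \Big\lfloor \frac{P-1-v}{u}\Big\rfloor,\ u\ell\Big\}.$$
Otherwise leave it unchanged, and call this a *skip*. Negative steps use the mirror image. Pushing a symbol means pushing both its counters.

Skips occur only at the $u^2\ell$ lowest and the $u^2\ell$ highest values. A uniform counter, once pushed, has density $1+\psi_i$ relative to the uniform law, where $\psi_i(v)=f(v-u)-f(v)$ and $f=0$ outside the range. This function equals $\mp1/(|u|\ell)$ on those two end zones and vanishes elsewhere. So
$$\mathbb E\psi_i=0,\qquad |\psi_i|\le1/\ell,\qquad \mathbb E\psi_i^2=\kappa .$$
A counter with density $1+a\psi_i$ is said to have *tilt* $a$.

*Resetting.* To reset a counter, redraw it from the density $1-\ell\psi_i$. Doing so with probability $p$ changes tilt $a$ into $a-p(a+\ell)$.

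*Testing.* Counter values $(v_i)$ *pass the test for $k$* if $|\Phi_k(v)|\le\Theta$, where
$$\Phi_k(v)=\sum_i c_i(k)\Big(v_i-\frac{P-1}{2}\Big),\qquad \Theta=\mu q^2P\sqrt{2d}.$$
By Hoeffding's inequality, uniform counters fail with probability at most $2e^{-2\mu^2}$. The choice of $P$ gives $4\Theta\le\eta\rho d/4$.

### B. The tree and its codes

Split the label into $2^\tau$ equal segments, padding with zeros if needed. Place them from left to right at the leaves of a binary tree of depth $\tau$. Node $(t,i)$, with $0\le i<2^t$, is the $i$th node at depth $t$. The *input* of a leaf is its segment, encoded by a good code. The input of any other node is the concatenation of the outputs of its two children.

Consider a node at depth $t\ge1$, and write $z,b,\epsilon$ for $z_t,b_t,\epsilon_t$. Put $\Lambda=\lceil\log\log m\rceil$, $\zeta=z\Lambda$, $\xi=\zeta\lceil\log m\rceil$, and
$$n_1=\xi^{170},\quad \delta_1=\xi^{-1},\qquad n_2=\zeta^{40},\quad \delta_2=\zeta^{-2}.$$
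The node is *narrow* if $z^{60}\le\Lambda$, and then we set $s=\lceil\sqrt\Lambda\rceil$ and $g=2^{sz^{15}}$. Otherwise it is *wide*, and we set $s=g=1$. In both cases $s^g\le m^{0.01}$ and $bn_1n_2\le m^{0.005}$.

Let $\mathcal E=[s]^g\times[n_0]$. A *view* is a subset of $\mathcal E$ obtained by fixing one of the first $g$ coordinates. There are $gs$ views, each of density $1/s$.

**Lemma 1.** *If $m^{0.9}\le|\mathcal E|\le m^2$, there is a binary linear code on $\mathcal E$ of rate at least $1-\epsilon$ such that the restriction of any codeword to any view $V$ is zero or has weight greater than $\epsilon^3|V|$.*

Cut the input into $b$-bit symbols. Place them in an array $w(e,i_1,i_2)$ indexed by $\mathcal E\times[n_1]\times[n_2]$, with $e$ in an information set of this code and $n_0$ as small as possible. Pad with zeros, and extend each of the $bn_1n_2$ binary rows to a codeword. The symbols that did not come from the input are *fillers*. The *main layer* of the node has the symbols of $w$.

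Next, encode each $w(e,\cdot,i_2)$ into $n_1'$ bits $w'(e,\cdot,i_2)$. Then encode each $w'(e,i_1',\cdot)$ into a *column* $w''(e,i_1',\cdot)$ of $n_2'$ bits. Both codes have relative distance at least $\epsilon^2$ and expand lengths by at most $1+\epsilon$, and $b_{t-1}$ divides $n_2'$. They exist by the Gilbert–Varshamov bound. The array $w''$ is the *output* of the node.

Each level expands lengths by $1+O(\epsilon_t)$. So every string at depth $t$ has length $\asymp m_t:=m2^{-t}$.

### C. Grouping and the auxiliary layers

The node draws a uniform view $V$. For $r=1,2$ it draws $J_r\subseteq[n_r]$, keeping each element independently with probability $\delta_r$. Labels whose arrays $w$ agree on
$$H=V\times J_1\times J_2$$
form a *group*. Each symbol lies in $H$ with probability $\delta=\delta_1\delta_2/s$.

A wide node has two auxiliary layers and a narrow node has three. Their symbols are bits. Auxiliary layer $r$ consists of $U_r$ *units* of $D_r$ symbols each. Each unit is attached to a *bundle* of symbols in the layer that it *feeds*.

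- **Layer 1** has one unit for each $e\in V$. The unit holds $(w(e,i_1,i_2))_{i_1\in J_1,i_2\in J_2}$, encoded by a good code into $D_1=40b\,\delta_1n_1\delta_2n_2$ bits. Its bundle consists of all the units $(e,\cdot)$ of layer 2.
- **Layer 2** has one unit for each $(e,i_1')$ with $e\in V$. The unit holds $(w'(e,i_1',i_2))_{i_2\in J_2}$, encoded by a good code into $D_2=20\delta_2n_2$ bits. Its bundle is the column $w''(e,i_1',\cdot)$. This column is taken in the parent's main layer if the node is wide, and in layer 3 if it is narrow.
- **Layer 3** has one unit for each block of $D_3=b_{t-1}$ bits of $w''$ with $e\in V$. Its bundle is the corresponding single symbol of the parent's main layer.

Contents are padded with zeros. They fit whenever $|J_r|\le2\delta_rn_r$ for $r=1,2$, and are truncated otherwise. All layers of the node use $\epsilon=\epsilon_t$, and the remaining parameters are as follows.

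| layer | $q$ | $\eta$ | $\mu$ | energy at most |
|---|---|---|---|---|
| main | $z$ | $\epsilon^{80}$ | $z^2$ | $z^{14}$ |
| 1 | 2 | $\epsilon^{4}$ | $n_1$ | $\xi^{341}$ |
| 2 | 2 | $\epsilon^{13}$ | $n_2$ | $\zeta^{81}$ |
| 3 | 2 | $\epsilon^{31}$ | $\sqrt s\,z^8$ | $\zeta^{17}$ |

The rates are defined in turn. Layer 1 and the main layers of the leaves have $\rho=1$. For an auxiliary layer, put $p_r=\rho/(\rho+\ell)$ and $\pi_r=1-(1-p_r)^{2D_r}$. The layer that it feeds has rate $\pi_r$, except that a main layer fed by layer 3 has rate $\pi_3/s$.

The root has only a main layer, whose symbols are those of its input. Its parameters are as in the table, except that we take $P=z_1^{6000}$ and define $\ell,\kappa,\Theta$ from this $P$. The bound $4\Theta\le\eta\rho d/4$ is not used at the root.

### D. Storage of the counters

An auxiliary layer has a separate table of counters for each value of its *hypothesis*. The hypothesis is $(V,J_1,J_2)$ for layer 1, $(V,J_2)$ for layer 2, and $V$ for layer 3. Only the table of the value actually drawn is *live*.

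The main layers share two bit arrays, both live. Each array is laid out along the interval $[-2,1)$, with $O(m)$ bits per unit length. Node $(t,i)$ stores its counters in array $t\bmod2$, inside
$$I(t,i)=\big[(i-2)2^{-t},\ (i-1)2^{-t}\big).$$

If $t'>t$ and $I(t',i')$ meets $I(t,i)$, then $I(t',i')\subseteq I(t,i)$. This gives $(i'+1)2^{-t'}\le i2^{-t}$. So:

> (★) A deeper node that shares storage with node $\nu$ has all its segments to the left of those of $\nu$.

**Lemma 2.** *Every layer has $\sigma\ge E/\epsilon$, the main layers fit in their intervals, and the number $B$ of live bits is $O(m)$. Moreover, at each node of depth $t\geq1$:*

1. *$D_rp_r\le m^{-0.4}$, and the main layer has $\rho/(\delta\ell)\le m^{-0.4}$.*
2. *If layer $r\le2$ feeds a layer of energy $E^+$, then $U_r\pi_r^2\ge D_r\ge(E^+/\epsilon)^2$.*
3. *The parent's main layer has energy at most $z$ and $\sigma\le z^{5000}$. If its rate is $\rho^+$, and the node's output forms $U$ bundles of it, then $U(\rho^+)^2\ge z^{16}$.*

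Here the output of a wide node is divided into bundles by columns, and that of a narrow node by single symbols.

### E. The run

All bits start uniform and independent. The run with label $j$ first pushes every symbol of the main layers of the leaves. It then performs rounds $t=\tau,\dots,1$. In round $t$, each node of depth $t$ does the following.

1. Reset each main counter in $H$ independently with probability $\rho/(\delta(\rho+\ell))$.
2. Push every symbol of layer 1.
3. For each auxiliary layer $r$ in turn, reset each counter independently with probability $p_r$. A unit *fires* if at least one of its counters is reset. Push the bundle of every unit that fires.

The round ends by pushing each filler at depth $t-1$ independently, with probability equal to the rate of its layer. Which symbols are pushed and which counters are reset depends only on the coins, and not on $j$ or on the counter values.

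The state $x$ consists of all coins and the initial values of the live bits. Its law does not depend on $j$. The state $y$ consists of the final values of both arrays and of *all* tables. Given $(x,j)$, the $B$ live bits of $y$ are determined and the others are uniform.

### F. The tests

The *prior content* of a layer is the content of its counters just before any of them is pushed.

Label $k$ *accepts $x$* if, in the run with label $k$ on $x$, the prior content of every live layer passes the test for $k$. Label $k$ *accepts $y$* if every main layer, and every table under its own hypothesis, passes the test for $k$.

At the root we also require $\Phi_k\in I_x$ for the prior content and $\Phi_k\in I_y$ for the final content. Here $I_x$ and $I_y$ are two fixed intervals of length $\eta\rho d/8$, common to all labels.

**Lemma 3.** *There are a constant $\alpha_0>0$, intervals $I_x,I_y$, and sets $\mathcal G_j$ of outcomes $(x,y)$ of the run with label $j$, with the following properties.*

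- *The average of $\Pr(\mathcal G_j)$ over $j$ is at least $\alpha_0$.*
- *On $\mathcal G_j$, label $j$ accepts $x$ and $y$, and none of the failures (F1)–(F5) listed in Section VI-C occurs.*
- *On $\mathcal G_j$, the density of the law of $y$ relative to the uniform law is at most 2.*

**Lemma 4.** *If $(x,y)\in\mathcal G_j$ and label $k$ accepts both $x$ and $y$, then $k=j$.*

## IV. Main results

**Theorem 1.** *There are constants $\alpha>0$ and $c$ such that for every $K\ge2$ there is an induced family of $K$ matchings between two sets of size $F\le K^c$, with each matching of size at least $\alpha F$.*

*Proof.* Let $F=2^{B-3}$. Let $X$ consist of $F$ independent samples of $x$. Independently, let $Y$ consist of $F$ uniform samples of $y$. Let $M_j$ be the set of pairs in $X\times Y$ that lie in $\mathcal G_j$ and share no endpoint with another such pair.

Each $M_j$ is a matching. Every vertex covered by $M_k$ is accepted by $k$, so Lemma 4 shows that the family is induced.

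The run gives the pairs $(x,y)$ that it can produce exactly $2^B$ times their weight under independent sampling. So a sampled pair lies in $\mathcal G_j$ with probability $2^{-B}\Pr(\mathcal G_j)$. Given such a pair, a new $y$ forms a pair of $\mathcal G_j$ with its $x$ with probability at most $2^{-B}$. By the density bound, a new $x$ does so with its $y$ with probability at most $2\cdot2^{-B}$. Hence
$$\mathbb E|M_j|\ \ge\ F^22^{-B}\Pr(\mathcal G_j)\,(1-3F2^{-B})\ \ge\ F\Pr(\mathcal G_j)/16 .$$
Since $|M_j|\le F$, some choice of $X$ and $Y$ has $|M_j|\ge\alpha_0F/32$ for at least $\alpha_02^m/32$ labels. Take $m=\log K+O(1)$, and recall that $B=O(m)$. ∎

### A. Every cache size

**Theorem 2.** *Let $\gamma\in(0,1)$ and $n=\lceil\alpha^{-1}\ln(1/\gamma)\rceil$. For all $K\ge2$ and all $N$, there is a scheme with uncoded placement and XOR delivery that has*
$$T\le2^n,\qquad S\le K^{cn}.$$

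*Proof.* Take the matchings of Theorem 1, and let $X_k\subseteq X$ be the set covered by $M_k$. Index the subpackets by $\mathbf x\in X^n$. User $k$ caches the subpackets that have no coordinate in $X_k$. These form a fraction at most $(1-\alpha)^n\le\gamma$.

For $\mathbf x$ not cached by $k$, let $\varphi_k(\mathbf x)\in(X\sqcup Y)^n$ be obtained by replacing each coordinate in $X_k$ with its partner in $M_k$. For each $\mathbf y\in(X\sqcup Y)^n$, the server sends the XOR of subpacket $\mathbf x$ of file $R_j$ over all $(j,\mathbf x)$ with $\varphi_j(\mathbf x)=\mathbf y$. The delay is at most $(2F)^n/F^n=2^n$.

Suppose that user $k$ needs $\mathbf x'$, and let $\mathbf y=\varphi_k(\mathbf x')$. Consider a term $(j,\mathbf x)$ of this transmission that $k$ has not cached. Some coordinate $x_i$ lies in $X_k$. No coordinate of $\mathbf y$ lies in $X_k$, so $(x_i,y_i)\in M_j$. Since $y_i\in Y$, it is covered by $M_k$. The family is induced, so $j=k$. As $\varphi_k$ is injective, $\mathbf x=\mathbf x'$. Thus user $k$ can cancel all other terms. ∎

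### B. Effective gains and multiple antennas

**Corollary 2.1.** *For fixed $\gamma$, under a subpacketization limit $S_{\max}\ge 2^{cn}$, the sum-DoF $K(1-\gamma)/T$ can be made at least a constant multiple of $\min\{K,S_{\max}^{1/(cn)}\}$.*

*Proof.* Serve the users in batches of $\min\{K,\lfloor S_{\max}^{1/(cn)}\rfloor\}$. ∎

For the scheme of [1], the corresponding gain grows only as $\log S_{\max}$.

**Corollary 2.2.** *In the $L$-antenna broadcast channel of [12], with $L<K$, delay $2^n$ is achievable with subpacketization $\lceil K/L\rceil^{cn}$.*

*Proof.* As in [12], form groups of at most $L$ users with identical caches, and apply Theorem 2 to the groups. Replace each term of each XOR by the zero-forced vector of the subpackets requested in that group. The caches cancel the terms of the other groups, and zero-forcing separates the users within a group. ∎

## V. Conclusions

At every fixed cache size, bounded delay requires only polynomial subpacketization. By [4], the exponent cannot be lowered to one within the class of placement delivery arrays.

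### A. Intuition on design

In [9], each bit of the label needs a counter with $\mathrm{poly}(m)$ values. This is the source of the $\log\log K$. By (1), a counter of the same range can instead carry $\Omega(\log m)$ bits, provided that its test is precise.

The resets make the test precise by cancelling the drift of the pushes. They act on two labels in the same way only if those labels are in the same group, so each node must also rule out the other groups. The auxiliary layers do this cheaply, and they leave a much sparser task for the parent. The parent's writes are then sparse enough to share storage with earlier nodes. So all levels of the tree together cost only $O(m)$ bits.

### B. Practicality of the result

The result is asymptotic. The constant $c$ is very large, $\alpha$ is very small, and the construction is probabilistic. We do not obtain a delay close to $1/\gamma$. Finding the best exponent remains open.

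## VI. Appendix

### A. Proof of Lemma 1

Draw $\lfloor\epsilon|\mathcal E|\rfloor$ independent parity checks as follows. Choose a uniform subset $A\subseteq[g]$ and uniform values for the coordinates in $A$. Then take a uniform subset of the positions having those values. Let the code be the kernel of these checks.

Fix a view $V$, defined by coordinate $a$, and a nonzero pattern on $V$ of density $\theta\le\epsilon^3$. With probability $1/(2s)$, a check has $a\in A$ with the value that defines $V$. Such a check is contained in $V$.

Project the support of the pattern onto the other $g-1$ coordinates. The image $Z$ has density at least $\theta$. For any subset $A'$ of these coordinates, $Z$ is contained in the product of its projections onto $A'$ and onto the complement of $A'$. The densities of these two projections therefore have product at least $\theta$, and so average at least $\sqrt\theta$.

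It follows that a check lies in $V$ and is violated by the pattern with probability at least $\sqrt\theta/(4s)$. The probability that no check does so is at most $\exp(-\epsilon|V|\sqrt\theta/5)$.

The number of patterns of density $\theta$ is at most $\exp(|V|\theta\ln(e/\theta))\le\exp(\epsilon|V|\sqrt\theta/10)$. Since $\theta\ge1/|V|$, a union bound over weights and views gives failure probability at most $gs|V|\exp(-\epsilon\sqrt{|V|}/10)<1$. ∎

### B. Proof of Lemma 2

We proceed from the leaves upward, and through the layers of each node in order. Every layer has $d\ge m^{0.9}$. The layers with $\rho=1$ have $\sigma\ge m^{0.45}>E/\epsilon$. For the other layers, $\sigma\ge E/\epsilon$ follows from items 2 and 3 for the layer that feeds them.

*Item 1.* This follows from (2), since $D_r$, $\mu$, $q^7$ and $1/\delta$ are all at most $m^{0.01}$. In particular $D_rp_r\le\pi_r\le2D_rp_r$. So (2) gives
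$$U_r\pi_r^2\asymp D_r\,\mu_r^2/(\epsilon^2\eta_r^4), \tag{3}$$
which exceeds $D_r$.

*Item 2.* The parent's energy is at most $z_{t-1}^{14}\le z$. Item 2 now follows from $D_1\ge\zeta^{169}$, $D_2\ge\zeta^{38}$ and the table.

*Item 3.* The parent's $\sigma^2$ is at most $3U(\rho^+)^2$ times the bundle size.

- For a wide node, $U(\rho^+)^2=U_2\pi_2^2$. By (3) this lies in $[\zeta^{38},\zeta^{119}]$. Bundles have at most $2n_2$ symbols, and $\zeta\le z^{61}$. So $\sigma^2\le\zeta^{160}\le z^{10^4}$.
- For a narrow node, $U=sU_3$ and $\rho^+=\pi_3/s$. So $U(\rho^+)^2=U_3\pi_3^2/s$, which lies in $[z^{16},z^{17}]$ by (3). The factor $s$ has cancelled, so this bound does not depend on $m$.

*Storage.* A main layer at depth $t$ has $\log P=O(b_t)$. For the leaves this uses $m\le z_\tau^{10^9}$, and for the other nodes it uses item 3. The layer has $d\asymp m_t/b_t$ symbols, so it occupies $O(m_t)$ bits and fits in its interval.

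The three auxiliary layers have $O(\delta_1m_t)$, $O(\delta_2m_t)$ and $O(m_t/s)$ counters. By (3), these counters have $O(\log m)$, $O(\log\xi)$ and $O(\log\Lambda)$ bits, respectively. Each live table therefore has $O(m_t/z_t)$ bits. The sum over all nodes is $O(m)$. ∎

### C. Proof of Lemma 3

Fix $j$. We repeatedly use the following identity. If $\mathbb E\psi=0$, then
$$\mathbb E\,\frac{(1+a\psi)(1+a'\psi)}{1+\bar a\psi}=1+(a-\bar a)(a'-\bar a)\,\mathbb E\frac{\psi^2}{1+\bar a\psi}. \tag{4}$$

**Mixing.** Let $n$ counters be divided into sets of size at most $D$. Suppose that each set independently has tilt $a+\beta$ with probability $\theta$, and tilt $a$ otherwise. Suppose that $|a+\theta\beta|\le\ell/2$. Put $E_0=n\kappa\theta^2\beta^2$ and $h=\theta^2n/D$. If $h\ge\max\{1,4E_0^2\}$, we claim that
$$\mathrm{TV}\big(\text{this law},\ \text{independent tilts }a+\theta\beta\big)\le 2E_0/\sqrt h. \tag{5}$$

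To see this, apply (4) to a set of size $D'$ and expand the product over its counters. The linear terms vanish. All higher central moments of a Bernoulli$(\theta)$ variable are at most $\theta$ in absolute value. So this set has $\chi^2\le\theta^2(e^v-1-v)\le\theta^2v^2$, where $v=2D'\kappa\beta^2\le2E_0/h\le1$. These bounds sum to at most $4E_0^2/h$, which gives (5).

**One round.** Let $\Pi_t$ be the law under which the main counters at depth $t$ independently have tilt equal to their rate, and all other bits are uniform. After the initial pushes the law is exactly $\Pi_\tau$. We show that round $t$ takes $\Pi_t$ to within $O(2^t\epsilon_t)$ of $\Pi_{t-1}$.

The nodes of depth $t$ act on disjoint bits. Their parents' counters lie in the other array and start uniform. So it suffices to treat one node, with error $O(\epsilon)$.

*Step 1: layers 1 and 2.* Condition on $(V,J_1,J_2)$. Suppose that layer $r\le2$ has independent tilts $\rho$, as layer 1 does after it is pushed. After the resets its counters are exactly uniform.

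Given the final values $v$ of a unit, the unit fired with probability
$$\pi(v)=1-\prod_i\big(1-p_r(1-\ell\psi_i(v_i))\big).$$
This has mean $\pi_r$ and variance at most $2D_rp_r^2$, and it is at most $4\pi_r$.

Let a pushed bundle have density $1+\Psi$. If it has $D'$ counters with parameter $\kappa^+$, then $\mathbb E\Psi^2\le2D'\kappa^+$, because $D'\kappa^+=O(E^+/(U_r\pi_r^2))\le1$. The unit and its bundle have joint density $1+\pi(v)\Psi$. By (4), its $\chi^2$-distance from $1+\pi_r\Psi$ is at most $8D_rp_r^2D'\kappa^+$. Summing over the units gives $O(E^+/D_r)=O(\epsilon^2)$.

So, with error $O(\epsilon)$, the table is uniform and the bundles are pushed independently of it, each with probability $\pi_r$. If the layer being fed is auxiliary, apply (5) with $a=0$, $\beta=1$ and $h=U_r\pi_r^2$. This replaces the bundle pushes by independent tilts $\pi_r$, again with error $O(\epsilon)$.

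The resulting law of the tables, and of the parent's counters, does not depend on $(J_1,J_2)$.

*Step 2: averaging over $J_1$ and $J_2$.* After the resets, the node's main counters have tilt $\rho-(\rho/\delta)\mathbf 1_H$. Given $(V,J_1,J_2)$, they are independent of the counters treated in Step 1.

Given $(V,J_2)$, apply (5) to the counters in $V\times[n_1]\times J_2$, divided according to $i_1$. Here $h=\delta_1^2n_1=\xi^{168}$ and $E_0=O(z^{14}s^2\delta_2^{-2})=O(\zeta^{19})$.

Then, given $V$, apply (5) to the counters over $V$, divided according to $i_2$. Here $h=\zeta^{36}$ and $E_0=O(\zeta^{15})$.

The condition on the mean tilt holds by Lemma 2(1). With error $O(\epsilon)$, the main counters now have tilt $\rho(1-s\mathbf 1_V)$. For a wide node this is zero, and we go to Step 4.

*Step 3: averaging over $V$ at a narrow node.* Let the reference law have uniform main counters and uniform layer-3 tables, with each of the $U$ parent symbols pushed independently with probability $\rho^+=\pi_3/s$. Let $G_V$ be the density, relative to this reference, of the law given $V$. Then $1+\chi^2=\mathbb E_{V,V'}\,\mathbb E[G_VG_{V'}]$ for independent views $V,V'$.

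The average of $(1-s\mathbf 1_V)(1-s\mathbf 1_{V'})$ over $\mathcal E$ is $s-1$ if $V=V'$. Otherwise it is $0$ or $-1$. The average of its absolute value is at most $s$. By (4), the main counters contribute a factor at most $e^{O(sz^{14})}$ if $V=V'$, and at most 1 otherwise.

By (4), parent symbol $i$ contributes the factor
$$1+K_i\big(\pi(v_i^V)\mathbf 1_V(i)-\rho^+\big)\big(\pi(v_i^{V'})\mathbf 1_{V'}(i)-\rho^+\big).$$
Here $v_i^V$ is the content of its unit in the table of $V$. Also $K_i=K_0(1+O(\rho^+))$, where $K_0=(1+\kappa^+)^2-1$ does not depend on $i$. By (2) and Lemma 2(3), $UK_0(\rho^+)^2=O(z)$.

- If $V=V'$, the bound $\pi(v)\le4s\rho^+$ shows that the product of these factors is at most $e^{O(sz)}$.
- If $V\ne V'$, the two tables are independent, so each $\pi(v)$ may be replaced by its mean $s\rho^+$. The product is then at most $e^{O(\rho^+sz)}$.

Therefore
$$\chi^2\le\frac{e^{O(sz^{14})}}{gs}+O(\rho^+sz)=O(\epsilon^2),$$
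since $g=2^{sz^{15}}$ and $\rho^+\le2m^{-0.4}$.

*Step 4: the parent.* In both cases the parent's bundles and fillers are now pushed independently with probability $\rho^+$. Apply (5) with $E_0=O(z)$ and $h\ge z^{16}$. This gives independent tilts $\rho^+$ with error $O(\epsilon)$, and completes the analysis of the round.

**All rounds.** At the start of round $t$, the law is within $\sum_{t'>t}O(2^{t'}\epsilon_{t'})=O(4^{-t}\epsilon_0)$ of $\Pi_t$. In particular, the prior content of each main layer at depth $t-1$ is this close to uniform. It is also independent of the coins that select the pushes in that layer. The prior content of an auxiliary table is exactly uniform, and is independent of the corresponding coins.

At the root, $\sigma\le z_1^{5000}$ and $P=z_1^{6000}$ give $2d\rho^2\kappa\le\epsilon_0^2$. So $\Pi_0$, and hence the law of $y$, is within $O(\epsilon_0)$ of uniform.

**Failures.** Consider the following events.

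- **(F1)** Label $j$ fails a test $|\Phi_j|\le\Theta$, on a prior content or on $y$.
- **(F2)** Some layer has more than $\eta\rho d/(8q^3)$ skips.
- **(F3)** Some node has $|J_r|>2\delta_rn_r$.
- **(F4)** In some auxiliary layer, the number of resets exceeds the number of fired units by more than $\epsilon^2\eta_r^2U_r\pi_r$.
- **(F5)** In some main layer, more than $\eta\rho d/(2q^2P)$ counters contain a bit that a shallower node pushes or resets.

Under the uniform laws, each of these has probability $O(\epsilon_t)$ at a given node of depth $t$, as we now check.

For (F1), use Hoeffding's bound and a union bound over the hypotheses. The three layers have at most $gs2^{n_1+n_2}$, $gs2^{n_2}$ and $gs$ of them.

For (F2), the expected number of skips is at most $2\rho d\cdot8q^2\ell/P\le\epsilon\eta\rho d/(8q^3)$. Apply Markov's inequality.

For (F3), use Chebyshev's inequality.

For (F4), the expected excess is at most $U_r(2D_rp_r)^2\le4m^{-0.4}U_r\pi_r$. Apply Markov's inequality.

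For (F5), only the depths $t'\le t-2$ use the same array. Each of them touches a given bit with probability at most twice its rate. By Lemma 2(3), it has $\sigma\le z_{t'+1}^{5000}\le\sqrt{z_t}$. It also has at least a constant times $d$ symbols, so its rate is $O(\sqrt{z_t/d})$. The expected number of touched counters is thus $O(t\sqrt{z_td}\,\log P)\le z_t\sqrt d$. The threshold in (F5) is at least $16z_t^2\sqrt d$, so Markov's inequality applies. At the root the event is empty.

Now sum over the nodes. Add the error $O(4^{-t}\epsilon_0)$ for each prior content at depth $t$, and the single error $O(\epsilon_0)$ for $y$. The total failure probability is $O(\epsilon_0)$. The set where the density of $y$ exceeds 2 has probability at most twice the distance from uniform, which is again $O(\epsilon_0)$. So with probability at least $1/2$, neither a failure nor this event occurs.

Finally, at the root $\Theta=O(\sqrt d)$ and $\rho d\ge\sqrt d$. Hence $[-\Theta,\Theta]$ is covered by a constant number of intervals of length $\eta\rho d/8$. By averaging, some pair $(I_x,I_y)$ of them retains a constant share $\alpha_0$ of the probability, on average over $j$. This defines the sets $\mathcal G_j$. ∎

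### D. Proof of Lemma 4

Consider the run with label $j$. Call a symbol *wrong* if its values under $j$ and $k$ differ. Call a layer *cleared* if at most $\eta\rho d$ of its pushed symbols are wrong.

**One layer.** Suppose that a live layer has the same prior content in the runs with labels $j$ and $k$. This always holds for the auxiliary layers, and for the root, whose interval meets no other.

Let $\Delta_i$ be the final value of counter $i$ minus its prior value. Both labels pass the tests on both contents, so
$$\Big|\sum_i\Delta_i\big(c_i(j)-c_i(k)\big)\Big|\le\eta\rho d/4 .$$
At the root this follows from the lengths of $I_x$ and $I_y$. Elsewhere it follows from $4\Theta\le\eta\rho d/4$.

Only wrong symbols contribute to the sum. By (1), each wrong pushed symbol would contribute at least 1 if nothing else happened to it. Each skip alters the sum by at most $2q^3$. Each counter that is afterwards reset or overwritten alters it by at most $q^2P$. Since (F2) does not occur,
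$$\#\{\text{wrong pushed symbols}\}\le\eta\rho d/2+q^2PR, \tag{6}$$
where $R$ is the number of counters of wrong symbols that are reset or overwritten. At the root $R=0$, so the root is cleared.

**Induction.** We claim the following for each non-root node $\nu$.

> If the main layer of the parent of $\nu$ is cleared, and $j$ and $k$ agree on all segments to the left of $\nu$, then they agree on the segments below $\nu$.

*The auxiliary layers are cleared.* We go backwards through them. Suppose that the layer fed by layer $r$ is cleared, and let $\eta^+$ be its parameter. By the table, and since $\epsilon_{t-1}=8\epsilon$, we have $\eta^+\le\epsilon^5\eta_r^2$.

If a unit contains a wrong symbol, the code distances make at least a fraction $\epsilon^2/4$ of its bundle wrong. The quantity $\rho d$ of the layer being fed is at most $3U_r\pi_r$ times the bundle size. So the number of fired units that contain a wrong symbol is at most
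$$12\eta^+\epsilon^{-2}U_r\pi_r\le\epsilon^2\eta_r^2U_r\pi_r .$$
In layer $r$ we have $U_r\pi_r\le2\rho d/\ell$. Since (F4) does not occur, $R\le4\epsilon^2\eta_r^2\rho d/\ell$. By (2), $q^2PR=O(\epsilon\eta_r\rho d)$. So (6) clears layer $r$.

*The two labels are in the same group.* Every symbol of layer 1 is pushed, so at most a fraction $\epsilon^4$ of its symbols are wrong. Its units are good codewords, and none is truncated because (F3) does not occur. So the contents differ for at most $4\epsilon^4|V|<\epsilon^3|V|$ positions $e\in V$. Apply Lemma 1 to the difference of each binary row indexed by $J_1\times J_2$. It follows that no symbol in $H$ is wrong.

*The main layer of $\nu$ is cleared.* By (★), its prior content is determined by $x$ and by the segments to the left of $\nu$. It is therefore the same in both runs, and (6) applies. The node's own resets lie in $H$, so they do not count towards $R$. Since (F5) does not occur, the overwrites contribute at most $\eta\rho d/2$ to (6). So the layer is cleared.

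*Conclusion of the claim.* Suppose first that $\nu$ is a leaf. Then all its symbols are pushed, and at least half of them come from its input. Different segments would make at least $d/8>\eta d$ symbols wrong, so the segments agree. If $\nu$ is not a leaf, apply the claim to its left child, and then to its right child.

Applying the claim to the two children of the root, in order, gives $k=j$. ∎
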